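# The sharp interface limit of the Navier–Stokes/Cahn–Hilliard system

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that model H, and more generally the Abels–Garcke–Grün model with different densities and viscosities, converges with rates to the two-phase Navier–Stokes/Mullins–Sekerka system. The result holds for well-prepared data in two and three dimensions, with no-slip and no-flux boundary conditions, for as long as the limit solution is smooth. It justifies the asymptotic expansion to every order.

## 1. The problem and the result

Let $\Omega\subset\mathbb R^d$, $d=2,3$, be a smooth bounded domain. Consider

$$
\begin{aligned}
\partial_t(\rho u)+\operatorname{div}(u\otimes F)-\operatorname{div}S+c\nabla\mu&=0,\\
\operatorname{div}u&=0,\\
\partial_tc+u\cdot\nabla c-\Delta\mu&=0,\\
\mu+\varepsilon\Delta c-\varepsilon^{-1}f(c)&=0,
\end{aligned}\tag{1}
$$

with $u=0$ and $\partial_nc=\partial_n\mu=0$ on $\partial\Omega$. Here $Du$ is the symmetric gradient and

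$$\rho=\alpha+\beta c,\qquad F=\rho u-\beta\nabla\mu,\qquad S=2\nu(c)Du-pI,\qquad f=W'.$$

This is the model of Abels, Garcke and Grün [4]. For $\beta=0$ it is model H. Note that $\partial_t\rho+\operatorname{div}F=0$.

We assume that, in a neighbourhood of $[-1,1]$, $W$ and $\nu$ are smooth and $\rho,\nu>0$. We also assume $W(\pm1)=W'(\pm1)=0$, $W''(\pm1)>0$, and $W>0$ on $(-1,1)$. This covers the quartic potential and, after normalization, the logarithmic one. Let $\theta''=f(\theta)$, $\theta(0)=0$, $\theta(\pm\infty)=\pm1$, and put $\sigma=\int_{\mathbb R}\theta'^2$.

In the formal limit, an interface $\Gamma_t=\partial\Omega_t^+$ separates $\Omega_t^+\Subset\Omega$ from $\Omega_t^-=\Omega\setminus\overline{\Omega_t^+}$. Let $r$ be its signed distance, positive in $\Omega_t^+$. Put $n=\nabla r$, $H=-\Delta r$, $[g]=g^+-g^-$, $\rho^\pm=\rho(\pm1)$, $\nu^\pm=\nu(\pm1)$, and $S_0=2\nu^\pm Du_0-p_0I$. The limit system is

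$$
\begin{aligned}
&\rho^\pm\partial_tu_0+\big((\rho^\pm u_0-\beta\nabla\mu_0)\cdot\nabla\big)u_0-\operatorname{div}S_0\pm\nabla\mu_0=0&&\text{in }\Omega_t^\pm,\\
&\operatorname{div}u_0=0,\qquad\Delta\mu_0=0&&\text{in }\Omega_t^\pm,\\
&[u_0]=0,\quad[S_0]n=0,\quad2\mu_0^\pm=\sigma H,\quad2(\partial_tr+u_0\cdot n)=[\partial_n\mu_0]&&\text{on }\Gamma_t,\\
&u_0=0,\qquad\partial_n\mu_0=0&&\text{on }\partial\Omega.
\end{aligned}\tag{2}
$$

For the physical pressure $p_0\pm\mu_0$, the condition $[S_0]n=0$ is the Young–Laplace law.

### Previous results

- Without flow, Alikakos, Bates and Chen [11] proved convergence of the Cahn–Hilliard equation to Mullins–Sekerka flow.
- For (1), Abels and Röger [8] (equal densities) and Abels and Lengeler [5] (different densities) proved convergence of subsequences to varifold solutions, without rates.
- The best quantitative result with flow is that of Abels and Marquardt [7]. It treats the stationary Stokes equation with constant viscosity, in two dimensions, for short times. It uses Dirichlet conditions for $c,\mu$ and a traction condition for $u$.
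- Abels, Fei, Liu and Moser [2] recently treated the Navier–Stokes/Allen–Cahn system in three dimensions with variable viscosity. They note that the problem for model H "has remained open for more than two decades", and announce work towards it. I know of no earlier proof.

### Main theorem

Write $\|\cdot\|$ and $(\cdot,\cdot)$ for the norm and product of $L^2(\Omega)$. Let $V$ be the space of solenoidal fields in $H_0^1$, and let $H_N^2$ be the space of $H^2$ functions with zero normal derivative. A *solution* of (1) means a weak solution with

$$u\in C_w([0,T];L^2)\cap L^2V,\qquad c\in C(\overline\Omega\times[0,T])\cap L^\infty H^1\cap L^2H_N^2,\qquad\mu\in L^2H^1,$$

which satisfies, for all $t$,

$$\mathsf E(t)+\int_0^t\!\!\int_\Omega\big(2\nu|Du|^2+|\nabla\mu|^2\big)\le\mathsf E(0),\qquad\mathsf E=\int_\Omega\Big(\frac\rho2|u|^2+\frac\varepsilon2|\nabla c|^2+\frac{W(c)}\varepsilon\Big).$$

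**Theorem 1.** Suppose (2) has a solution on $[0,T]$ whose interface is smooth and whose fields are smooth up to the boundary of each phase. Let $N\ge17$. There are $\varepsilon_0,C>0$ and approximations $(u_A,c_A,\mu_A)$, constructed in Section 6, with the following property. If $\varepsilon\le\varepsilon_0$, every solution of (1) with $c(0)\in H_N^2$ and

$$\|u(0)-u_A(0)\|+\|c(0)-c_A(0)\|_{H^2}\le\varepsilon^N$$

satisfies, on all of $[0,T]$,

$$\|u-u_A\|_{L^\infty L^2\cap L^2H^1}+\|c-c_A\|_{L^\infty H^2}+\|\mu-\mu_A\|_{L^2H^1}\le C\varepsilon^{N-10}.\tag3$$

Moreover,

$$
\begin{aligned}
\|u-u_0\|_{L^\infty L^2}+\|c-\theta(r_\varepsilon/\varepsilon)\|_{L^\infty(\Omega\times(0,T))}&\le C\varepsilon,\\
\|u-u_0\|_{L^2H^1}+\|\mu-\mu_0\|_{L^2H^1}&\le C\varepsilon^{1/2}.
\end{aligned}\tag4
$$

Here $r_\varepsilon$ is the signed distance to a normal graph $\Gamma_t^\varepsilon$ over $\Gamma_t$, whose height is $O(\varepsilon)$ in every $C^k$.

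Solutions in this class exist globally in the two standard cases.

- For the logarithmic potential, arbitrary densities and affine viscosity, they exist for $C^3$ phase data such as $c_A(0)$. See [1] and [3, Theorems 1.1, 2.1, 2.4].
- For $\beta=0$, quartic $W$ and $\nu$ bounded above and below, Galerkin's method applies. Then $c$ is continuous because $\partial_tc+\varepsilon\Delta^2c\in L^\infty((H_N^2)')$.

As in [7, 11], a smooth limit and well-prepared data are hypotheses. For local well-posedness of (2) with $\beta=0$, see [9].

### Method

We follow the approximation-and-stability scheme of [11, 13]. The starting point for stability is the perturbation estimate of Olshanskii and Shakipov [16], devised for a surface finite element method. They cancel the transport error against the capillary error, and test the phase equation with the difference of the nonlinearities. This controls the error in energy norms, but Grönwall's inequality then gives a constant exponential in a power of $1/\varepsilon$.

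We keep their estimate, and bound its large term by the dissipation of a second estimate in negative norms. There we apply the inverse of the Stokes operator with viscosity $\nu(c_A)$ to a corrected momentum error. In this norm all linear coupling terms are of lower order, uniformly in $\varepsilon$. The constant-coefficient inverse Stokes operator was used to prove uniqueness at fixed $\varepsilon$ in [15].

## 2. Reduction to two propositions

For arbitrary fields define the residual

$$R_1=\rho\partial_tu+(F\cdot\nabla)u-\operatorname{div}S+c\nabla\mu,$$

and let $R_2,R_3,R_4$ be the left sides of the last three equations in (1).

In Sections 2–4, $\Gamma=\Gamma_t^\varepsilon\subset\Omega$ is a family of interfaces, smooth in $(t,\varepsilon)$ up to $\varepsilon=0$. The symbols $r$, $n$ and the nearest-point projection $s$ refer to this family. Fix $\delta>0$ such that $(s,r)$ are coordinates on $\{|r|<4\delta\}\subset\Omega$, with $dx=J\,ds\,dr$. Put $U=\{|r|<2\delta\}$ and $z=r/\varepsilon$.

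Choose a cutoff $\zeta(r)$ supported in $U$, equal to $1$ for $|r|\le\delta$, with $\hat\zeta=(1-\zeta^2)^{1/2}$ smooth. Choose $\zeta_1(r)$ supported in $\{|r|<3\delta\}$ and equal to $1$ on $U$. Set

$$\kappa=\varepsilon^{-1}\zeta(r)\theta'(z),\qquad\omega=1+\frac{\mathbf 1_U}{\varepsilon(1+z^2)},\qquad Z_i=\zeta_1(\partial_i-n_i\partial_r).$$

We write $Z$ for any of the tangential fields $Z_i$. Constants are independent of $t$ and of small $\varepsilon$.

Call a $C^3$ family $(u_A,p_A,c_A,\mu_A)$ *layered* if it satisfies the boundary conditions of (1), $\operatorname{div}u_A=0$, and the following bounds.

- **(A1)** Where $|r|\ge\delta$, $c_A=\pm1+O(\varepsilon)$. In $U$,
$$c_A=\theta(z)+\varepsilon c_1(s,t,z)+O\big(\varepsilon^2(1+|z|)\big),$$
where $|c_1|\le C$ and $\int_{\mathbb R}f''(\theta)\theta'^2c_1\,dz=0$.
- **(A2)** $|\nabla c_A-\kappa n|\le C$ and $|\partial_tc_A|\le C\omega$.
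- **(A3)** The functions $u_A$, $\partial_tu_A$, $\nabla u_A$, $Z\nabla u_A$, $\varepsilon\nabla^2u_A$ and $\nabla\mu_A$ are uniformly bounded, and $|\partial_t\nabla u_A|\le C\omega$.

Put $\mathcal R=\sup_t\big(\|R_1\|_{L^\infty}+\|R_3\|_{L^\infty}+\|R_4\|_{W^{1,\infty}(\Omega)}\big)$.

**Proposition 2 (approximation).** For every $N$ there is a layered family with $\mathcal R\le C\varepsilon^N$ that satisfies the bounds (4), with $\Gamma_t^\varepsilon$ as in Theorem 1.

**Proposition 3 (stability).** Consider a layered family and a solution of (1) with $c(0)\in H_N^2$ and $\int c_A(t)=\int c(0)$ for all $t$. Suppose that $0<\eta\le\varepsilon^{15}$ and

$$\mathcal R+\|u(0)-u_A(0)\|+\|c(0)-c_A(0)\|_{H^2}\le C_0\eta.$$

Then, for small $\varepsilon$, the left side of (3) is at most $C\varepsilon^{-8}\eta$.

*Proof of Theorem 1.* Take the family of Proposition 2. Add to $c_A$ the function $\gamma(t)$ that makes its mass equal to that of $c(0)$. Since $\gamma'$ is minus the mean of $R_3$, we have $|\gamma|+|\gamma'|\le C\varepsilon^N$. The family remains layered, and now $\mathcal R\le C\varepsilon^{N-2}$. Proposition 3 with $\eta=\varepsilon^{N-2}$ gives (3). The embedding $H^2\subset L^\infty$ then gives (4). ∎

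## 3. Estimates near the layer

Define

$$\|g\|_*=\|g\|+\operatorname*{ess\,sup}_{|r|<2\delta}\|g(\cdot,r)\|_{L^2(\Gamma)}.$$

Integration along normals gives

$$\int_\Omega\omega|g||g'|\le C\|g\|_*\|g'\|_*,\qquad\|g\|_*^2\le C\|g\|\big(\|g\|+\|\partial_rg\|_{L^2(U)}\big).\tag5$$

Let $\mathcal A$ be the Neumann operator $-\Delta$ on functions of mean zero, and let

$$Q(e)=\int_\Omega\big(\varepsilon|\nabla e|^2+\varepsilon^{-1}f'(c_A)e^2\big).$$

The next lemma is a form of Chen's spectral estimate [12]; see also [7]. We prove the version that we need.

**Lemma 4.** There is $\lambda>0$ with the following property. Let $e\in H^1$ have mean zero, and put $\psi=\mathcal A^{-1}e$ and $\mathcal D=Q(e)+\lambda\|\nabla\psi\|^2$. Then $e=a(s)\kappa+b$, where

$$\|a\|_{H^1(\Gamma)}^2+\varepsilon\|\nabla b\|^2+\varepsilon^{-1}\|b\|^2+\|\nabla\psi\|^2\le C\mathcal D.\tag6$$

In particular,

$$\|\nabla e\|^2\le C\varepsilon^{-3}\mathcal D,\qquad\int_\Omega|e||g|\le C\mathcal D^{1/2}\|g\|_*.\tag7$$

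*Proof.* We have $Q(e)\ge Q(\zeta e)+Q(\hat\zeta e)-C\varepsilon\|e\|^2$. On the support of $\hat\zeta$, $f'(c_A)\ge C^{-1}$.

Regard $g=J^{1/2}\zeta e$ as a function on $\Gamma\times\mathbb R$. Put $q=\varepsilon^{-1}(f'(c_A)-f'(\theta))\mathbf 1_U$. Integrating the term $J^{-1}J_r\,gg_r$ by parts gives

$$Q(\zeta e)\ge\int_\Gamma\!\int_{\mathbb R}\Big(\varepsilon g_r^2+\varepsilon^{-1}f'(\theta)g^2+qg^2+C^{-1}\varepsilon|\nabla_sg|^2-C\varepsilon g^2\Big)dr\,ds.$$

For each $s$, split $g=a(s)\varepsilon^{-1}\theta'(z)+g^\perp$ orthogonally in $L^2(\mathbb R)$. The operator $-\partial_z^2+f'(\theta)$ has the positive ground state $\theta'$, with eigenvalue zero and a spectral gap. So the first two terms control $\varepsilon\|g_r^\perp\|^2+\varepsilon^{-1}\|g^\perp\|^2$. Also,

$$\varepsilon\int|\nabla_sg|^2dr=\sigma|\nabla_sa|^2+\varepsilon\int|\nabla_sg^\perp|^2dr.$$

By (A1), $q$ is bounded and

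$$\int q\,\varepsilon^{-2}\theta'^2dr=\varepsilon^{-1}\int f''(\theta)c_1\theta'^2dz+O(1)=O(1).$$

The cross term in $\int qg^2dr$ is at most $C|a|\varepsilon^{-1/2}\|g^\perp\|_{L^2(\mathbb R)}$. Define

$$\mathcal E=\|a\|_{H^1}^2+\varepsilon\|\nabla g^\perp\|^2+\varepsilon^{-1}\|g^\perp\|^2+\varepsilon\|\nabla(\hat\zeta e)\|^2+\varepsilon^{-1}\|\hat\zeta e\|^2.$$

Since $\varepsilon\|e\|^2\le\sigma\|a\|_{L^2}^2+\varepsilon^2\mathcal E$, we obtain $Q(e)\ge C^{-1}\mathcal E-C\|a\|_{L^2}^2$.

The remainder is

$$b=(J^{-1/2}-1)a\kappa+\zeta J^{-1/2}g^\perp+\hat\zeta^2e.$$

As $J=1+O(r)$, it satisfies $\varepsilon\|\nabla b\|^2+\varepsilon^{-1}\|b\|^2\le C\mathcal E$.

Finally, pair $-\Delta\psi=a\kappa+b$ with $\zeta a/J$. Since $\int\zeta\kappa\,dr\to2$,

$$\|a\|_{L^2}^2\le C(\|\nabla\psi\|+\|b\|)\|a\|_{H^1}\le C\|\nabla\psi\|\mathcal E^{1/2}+C\varepsilon^{1/2}\mathcal E.$$

Young's inequality gives (6). The bounds (7) follow from (6) and (5). ∎

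**Lemma 5.**

(a) If $\Phi\in H^1$ and $\Delta\Phi=\operatorname{div}G+g$, with $G\in H^1$ and $g\in L^2$, then

$$\|\nabla\Phi\|_*\le C\Big(\|\nabla\Phi\|+\|g\|+\|G\|_*+\sum_i\|Z_iG\|\Big).$$

In particular, $\|\nabla\psi\|_*\le C\mathcal D^{1/2}$ in Lemma 4.

(b) Let $\nu_A=\nu(c_A)$ and $\Pi\in L^2$. If $v\in V$ solves $-\operatorname{div}(2\nu_ADv)+\nabla\pi=\Pi$, then

$$\|v\|_{H^2}\le C\varepsilon^{-1}\|\Pi\|,\qquad\|\nabla v\|_*^2\le C\|\nabla v\|\,\|\Pi\|.$$

*Proof.* For a vector field $Y\in L^2\cap H^1_{\rm loc}$ we have

$$\|\operatorname{div}(ZY)\|_{H^{-1}}\le C(\|\operatorname{div}Y\|+\|Y\|),\qquad\partial_r(Y\cdot n)=\operatorname{div}Y-\sum_iZ_iY_i\ \text{ in }U.\tag8$$

The inequality holds because $Z$ and $[\operatorname{div},Z]$ are first-order operators with uniformly smooth coefficients.

(a) Take $Y=\nabla\Phi-G$. Then $ZY=\nabla Z\Phi-ZG+O(|\nabla\Phi|)$. Pairing $\operatorname{div}(ZY)$ with $Z\Phi\in H_0^1$ bounds $\|\nabla Z\Phi\|$ by the asserted right side. The identity in (8) then bounds $\partial_r(Y\cdot n)$ in $L^2(U)$. Apply (5) to $Z_i\Phi$ and $\zeta_1Y\cdot n$.

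For $\psi$, take $G=-a\zeta\theta(z)n$ and $g=-b+a\theta(z)\operatorname{div}(\zeta n)$.

(b) Normalize $\int\pi=0$ and put $\Sigma=2\nu_ADv-\pi I$. We use the standard Stokes estimate for $v'\in H_0^1$ and $\pi'\in L^2$:

$$\|\nabla v'\|+\|\pi'\|\le C\Big(\|\operatorname{div}(2\nu_ADv'-\pi'I)\|_{H^{-1}}+\|\operatorname{div}v'\|+\Big|\int\pi'\Big|\Big).\tag9$$

It follows from Korn's inequality and the inf-sup condition, and uses only the upper and lower bounds of $\nu_A$. In particular, $\|\nabla v\|+\|\pi\|\le C\|\Pi\|$. Moreover,

$$-\Delta v+\nabla(\pi/\nu_A)=\Pi/\nu_A-\Sigma\nabla(\nu_A^{-1}).$$

Stokes regularity [14] gives $\pi\in H^1$ and the $H^2$ bound.

By (A2), $Z\nu_A$ is bounded. Hence

$$Z\Sigma=2\nu_AD(Zv)-(Z\pi)I+O(|\nabla v|),\qquad\operatorname{div}Zv=O(|\nabla v|),\qquad\Big|\int Z\pi\Big|\le C\|\pi\|.$$

Apply (8) to the rows of $\Sigma$, and (9) to $(Zv,Z\pi)$. This gives

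$$\|\nabla Zv\|+\|Z\pi\|+\|\partial_r(\Sigma n)\|_{L^2(U)}\le C\|\Pi\|.$$

Let $y$ be the tangential part of $\Sigma n$ in $U$. It contains no pressure, so $|y|\le C|\nabla v|$. By (5), the squared $L^2(\Gamma)$ norms of $y(\cdot,r)$ and $Z_iv(\cdot,r)$ are at most $C\|\nabla v\|\|\Pi\|$.

These quantities control $\nabla v$ pointwise in $U$. Indeed, the tangential part of $\partial_rv$ is $y/\nu_A-(n\cdot Z_iv)_i$, and its normal part is $-\sum_iZ_iv_i$. ∎

The next lemma controls the linearized capillary force. Incompressibility is used in a related way in [6].

**Lemma 6.** For $e$ as in Lemma 4 and $v\in V\cap H^2$,

$$\varepsilon|(Dv\,\nabla c_A,\nabla e)|\le C\mathcal D^{1/2}\|\nabla v\|_*.$$

*Proof.* Write $\nabla e=a\kappa_rn+\kappa\nabla a+\nabla b$. We have

$$\kappa+\varepsilon|\kappa_r|\le C\omega,\qquad|\varepsilon\nabla c_A|^2\le C\varepsilon\omega\le C.$$

Thus (5) and (6) bound the contributions of $\kappa\nabla a$ and $\nabla b$. They also bound the product of $a\kappa_rn$ with $\varepsilon(\nabla c_A-\kappa n)=O(\varepsilon)$. The remaining term is

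$$\int\varepsilon\kappa\kappa_r\,G(r)\,dr=-\frac12\int\varepsilon\kappa^2G'(r)\,dr,\qquad G(r)=\int_\Gamma a\,(n\cdot\partial_rv)\,J\,ds.$$

Since $\operatorname{div}v=0$, the quantity $n\cdot\partial_rv$ is minus the surface divergence of $v$ on the level set of $r$. Integrating by parts there gives

$$G(r)=\int_\Gamma v\cdot\big(\nabla a-a(\Delta r)n\big)J\,ds.$$

The factor multiplying $v$ is linear in $(a,\nabla_sa)$, with coefficients smooth in $r$. Therefore $|G'|\le C\|a\|_{H^1}\|\nabla v\|_*$. Finally, $\int\varepsilon\kappa^2dr\le\sigma$. ∎

## 4. Proof of Proposition 3

Put $w=u-u_A$, $e=c-c_A$, $m=\mu-\mu_A$, and

$$\phi=\varepsilon^{-1}(f(c)-f(c_A))-R_4,\qquad B(t)^2=\eta^2+\varepsilon^{-4}\int_0^t\|\nabla e\|^2.$$

Both $e$ and $R_3$ have mean zero. Let $[0,t^*]$ be the largest subinterval of $[0,T]$ starting at $0$ on which

$$B\le\varepsilon^{11},\qquad\|e\|_{L^\infty}\le\varepsilon.\tag{10}$$

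By continuity, $t^*>0$. We work on this interval, where $\rho=\rho(c)$ and $\nu=\nu(c)$ are bounded above and below.

The error equations are

$$\partial_te+\operatorname{div}(cw+eu_A)=\Delta m-R_3,\qquad m=-\varepsilon\Delta e+\phi,\tag{11}$$

and, in $V'$,

$$
\begin{aligned}
\partial_t(\rho w)+\operatorname{div}(w\otimes F)&-\operatorname{div}\big(2\nu Dw+2(\nu-\nu_A)Du_A\big)\\
&+c\nabla m+e\nabla\mu_A-\beta(\nabla m\cdot\nabla)u_A+K=0.
\end{aligned}\tag{12}
$$

Here $K=\beta e\,\partial_tu_A+((\rho w+\beta eu_A)\cdot\nabla)u_A+R_1$, so $|K|\le C(|e|+|w|+\eta)$.

We first record the regularity needed below. By (11),

$$\partial_te+\varepsilon\mathcal A^2e=\operatorname{div}(\nabla\phi-cw-eu_A)-R_3\in L^\infty((H^1)').\tag{13}$$

The semigroup $e^{-\varepsilon t\mathcal A^2}$ maps $(H^1)'$ to $H_N^2$ with norm at most $C(\varepsilon t)^{-3/4}$. Hence $c\in C([0,t^*];H_N^2)$. It follows that $f(c)\in L^\infty H_N^2$ and $u\cdot\nabla c\in L^2L^2$. Maximal regularity gives $c\in H^1L^2\cap L^2H^4$ and $\mu\in L^2H^2$. In particular, $\partial_t(\rho w)\in L^1V'$.

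**Step 1: the energy-norm estimate, following [16].** Subtract the free energy identity from the energy inequality. Then subtract the momentum equation tested with $u_A$, and add $\partial_t\rho+\operatorname{div}F=0$ tested with $|u_A|^2/2$. The result is (12) tested with $w$, as an inequality integrated from time zero:

$$\frac12\frac d{dt}\int\rho|w|^2+\int2\nu|Dw|^2+(c\nabla m,w)\le C(\|w\|+\|\nabla m\|+\eta)\|w\|+C\|e\|\|\nabla w\|.$$

Testing (11) with $m$ gives

$$\frac\varepsilon2\frac d{dt}\|\nabla e\|^2+\|\nabla m\|^2=(cw+eu_A,\nabla m)-(R_3,m)-(\partial_te,\phi).$$

The terms $(cw,\nabla m)$ cancel in the sum. For the last term, test (11) with the nonlinearity itself:

$$(\partial_te,\phi)=(cw+eu_A-\nabla m,\nabla\phi)-(R_3,\phi).$$

By (A2) and Poincaré's inequality, $\|\nabla\phi\|\le C\varepsilon^{-2}\|\nabla e\|+C\eta$. Use Young's inequality, and apply Grönwall's inequality only to the term $C\|w\|^2$. This gives

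$$\sup_{[0,t]}\big(\|w\|^2+\varepsilon\|\nabla e\|^2\big)+\int_0^t\big(\|\nabla w\|^2+\|\nabla m\|^2\big)\le CB(t)^2.\tag{14}$$

The right side of (13) is therefore $O(\varepsilon^{-5/2}B)$ in $(H^1)'$. Duhamel's formula yields

$$\sup_{[0,t]}\|e\|_{H^2}\le C\varepsilon^{-4}B(t).\tag{15}$$

**Step 2: the phase error in a negative norm.** Test (11) with $\psi=\mathcal A^{-1}e$. Since $u_A\in V$,

$$(eu_A,\nabla\psi)=(\nabla u_A,\nabla\psi\otimes\nabla\psi).$$

Taylor's formula and (7) give

$$(m,e)\ge Q(e)-C\eta\mathcal D^{1/2}-C\mathcal N_1,\qquad\mathcal N_1=\varepsilon^{-1}\|e\|_{L^\infty}\|e\|^2.$$

Thus

$$\frac d{dt}\|\nabla\psi\|^2+\mathcal D\le C\big(\|\nabla\psi\|^2+\|w\|\|\nabla\psi\|+\eta^2+\mathcal N_1\big).\tag{16}$$

**Step 3: the momentum error in a negative norm.** The term $\beta(\nabla m\cdot\nabla)u_A$ in (12) is not controlled by $\mathcal D$. We absorb it into the time derivative. Let $P_\nabla$ be the orthogonal projection onto gradients. By (11),

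$$\nabla\partial_t\psi=-\nabla m+P_\nabla(cw+eu_A)-\nabla\mathcal A^{-1}R_3.$$

Define the corrected momentum error

$$\Pi=\rho w+\beta(\nabla\psi\cdot\nabla)u_A,$$

and let $v$ be as in Lemma 5(b). Then $(\Pi,v)=\int2\nu_A|Dv|^2$ is comparable to $\|\nabla v\|^2$. Also,

$$(2\nu_ADw,Dv)=(\Pi,w)\ge C^{-1}\|w\|^2-C\|\nabla\psi\|^2.$$

We have $\Pi\in W^{1,1}(V')$. Differentiating the equation for $v$, and using (A2) and (5), gives

$$\frac d{dt}(\Pi,v)=2\langle\partial_t\Pi,v\rangle-\int2(\partial_t\nu_A)|Dv|^2\le2\langle\partial_t\Pi,v\rangle+C\|\nabla v\|_*^2.$$

Put $G_j=v\cdot\partial_ju_A$. Testing (12) with $v$ gives $\langle\partial_t\Pi,v\rangle+(\Pi,w)=I_1+I_2+I_3+I_4$, where

$$
\begin{aligned}
I_1&=(w\otimes F,\nabla v)-(K,v),\\
I_2&=-\big(2(\nu-\nu_A)(Du_A+Dw),Dv\big),\\
I_3&=-(c\nabla\mu-c_A\nabla\mu_A,v),\\
I_4&=\beta\big((\nabla\psi\cdot\nabla)\partial_tu_A,v\big)+\beta(cw+eu_A,P_\nabla G)-\beta(\nabla\mathcal A^{-1}R_3,G).
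\end{aligned}
$$

We claim that

$$\sum_j|I_j|\le C(\|w\|+\eta)\|\nabla v\|+C\mathcal D^{1/2}\|\nabla v\|_*+C\mathcal N_2,\tag{17}$$

where

$$\mathcal N_2=\|\nabla v\|_{L^3}\Big((\|w\|+\|\nabla m\|+\|\nabla e\|)\|\nabla w\|+\varepsilon\|\nabla e\|\|e\|_{H^2}\Big).$$

For $I_1$ and $I_2$, use $F=O(1)+\rho w-\beta\nabla m$, the bound $|\nu-\nu_A|\le C|e|$, estimate (7), and $H^1\subset L^6$.

For $I_3$, integration by parts gives

$$I_3=2\varepsilon(Dv\,\nabla c_A,\nabla e)+\varepsilon(Dv\,\nabla e,\nabla e)+(c_A\nabla R_4,v).$$

Lemma 6 bounds the first term, and $C\mathcal N_2$ bounds the second.

For $I_4$, (A3) and (5) give $\|G\|_*+\|ZG\|\le C\|\nabla v\|$. Lemma 5(a) then gives $\|P_\nabla G\|_*\le C\|\nabla v\|$, so (7) handles the middle term. The first term is at most

$$C\int\omega|\nabla\psi||v|\le C\|\nabla\psi\|_*\|v\|_*\le C\mathcal D^{1/2}\|\nabla v\|.$$

The residual terms are $O(\eta\|\nabla v\|)$. This proves (17).

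**Step 4: conclusion.** Lemma 5(b) gives

$$\|\nabla v\|_*^2\le C\|\nabla v\|(\|w\|+\|\nabla\psi\|).$$

Put $Y=\|\nabla\psi\|^2+(\Pi,v)$. Adding Steps 2 and 3 and using Young's inequality, we obtain

$$Y'+C^{-1}(\mathcal D+\|w\|^2)\le C\big(Y+\eta^2+\mathcal N_1+\mathcal N_2\big).\tag{18}$$

The constant does not depend on $\varepsilon$.

By (14), $\|\nabla v\|_{L^3}\le C\varepsilon^{-1}\|\Pi\|\le C\varepsilon^{-3/2}B$. By definition, $\|\nabla e\|_{L^2(0,t;L^2)}\le\varepsilon^2B$. Together with (14) and (15), this gives

$$\int_0^t(\mathcal N_1+\mathcal N_2)\le C\varepsilon^{-3}B^3.$$

Since $Y(0)\le C\eta^2$, Grönwall's inequality and (7) yield

$$B^2\le\eta^2+C\varepsilon^{-7}\int_0^t\mathcal D\le C\varepsilon^{-7}\eta^2+C\varepsilon^{-10}B^3.$$

By (10), the last term can be absorbed. Hence $B\le C\varepsilon^{-7/2}\eta\le C\varepsilon^{23/2}$.

With (15), both inequalities in (10) are now strict at $t^*$. Therefore $t^*=T$. The proposition follows from (14), (15) and $|\int m|=|\int\phi|\le C(\varepsilon^{-1}\|e\|+\eta)$. ∎

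## 5. The linearized free boundary problem

From now on $r,s,n$ refer to the limit interface $\Gamma_t$. Near $\partial\Omega$ we put $r=-\operatorname{dist}(\cdot,\partial\Omega)$, and define $s,n$ accordingly. For a function $h$ on the interface, let $\dot h=(\partial_t+u_0\cdot\nabla)(h\circ s)$.

Consider the following problem, in which $L_1,L_2$ are pointwise linear maps:

$$
\begin{aligned}
&\rho^\pm\partial_tw-\operatorname{div}(2\nu^\pm Dw-qI)=L_1(w,\nabla w,\nabla m)+g_1&&\text{in }\Omega_t^\pm,\\
&\operatorname{div}w=g_2,\qquad\Delta m=g_3&&\text{in }\Omega_t^\pm,\\
&[w]=h\mathbf a+g_4,\qquad[2\nu Dw-qI]n=L_2(h,\nabla_\Gamma h)+g_5&&\text{on }\Gamma_t,\\
&2m^\pm=\sigma\Delta_\Gamma h+b^\pm h+g_6^\pm&&\text{on }\Gamma_t,\\
&2\dot h=2w^-\cdot n-[\partial_nm]+bh+g_7&&\text{on }\Gamma_t,\\
&w=g_8,\qquad\partial_nm=g_9&&\text{on }\partial\Omega.
\end{aligned}\tag{19}
$$

**Lemma 7.** Let all coefficients and data be smooth, up to the boundary of each phase, for $t\in[0,T]$. Assume $\mathbf a\cdot n=0$ and

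$$\int_\Omega g_2+\int_{\Gamma_t}g_4\cdot n=\int_{\partial\Omega}g_8\cdot n.\tag{20}$$

Then (19) has a solution that is smooth in the same sense. No initial values are prescribed.

*Proof.* We use three standard elliptic facts [10, 14, 17]. Bulk Sobolev spaces are taken phase by phase.

- **(E1)** Let $j\ge1$. Give the stationary two-phase Stokes problem a force in $H^{j-1}$, a divergence in $H^j$, a velocity jump and boundary velocity in $H^{j+1/2}$, and a traction jump in $H^{j-1/2}$. Under (20), it has a solution in $H^{j+1}\times H^j$, unique up to a constant pressure.
- **(E2)** Let $\Lambda^\pm$ be the Dirichlet-to-Neumann maps of the phases, with zero Neumann data on $\partial\Omega$. They and $\Lambda=\Lambda^++\Lambda^-$ are nonnegative elliptic operators of order one.
- **(E3)** The Stokes extension $\ell$ of tangential fields from $\Gamma_0$ into $\Omega_0^+$ maps $H^{1/2}$ to $H^1$. By duality with $H^2$ regularity, it also maps $H^{-1/2}$ to $L^2$. We extend it by zero to $\Omega_0^-$.

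*Reduction.* Subtracting solutions of stationary problems, we may assume that $g_2,g_3,g_4,g_6^\pm,g_8,g_9$ vanish. Then $m$ is determined by $h$, and

$$\|m\|_{H^1}\le C\|h\|_{H^{5/2}},\qquad-2[\partial_nm]=\sigma\Lambda\Delta_\Gamma h+\Lambda^+(b^+h)+\Lambda^-(b^-h).$$

Choose smooth diffeomorphisms of $\overline\Omega$ taking $\Gamma_0$ to $\Gamma_t$. Pull back scalars by composition and velocities by the Piola transform. The latter preserves solenoidality, continuity and tangency. We keep the same letters.

Extend the diffeomorphisms, coefficients and data smoothly to $[-\tau,T]$ for a small $\tau>0$, keeping $\mathbf a$ tangential. Arrange that the data vanish near $-\tau$. We solve with zero values at $-\tau$.

*Time regularity.* Write $w=y+\ell(h\mathbf a)$ with $y\in V$. The momentum equation now contains $\ell(\mathbf a\,\partial_th)$. Substitute for $\partial_th$ from the interface equation. By (E3), the resulting term is bounded in $L^2$ by $C(\|y\|_{H^1}+\|h\|_{H^{5/2}})$, plus data.

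Test the momentum equation with $y'\in V$ and the interface equation with $(1-\Delta_\Gamma)h'$, using the metric and measure of time $t$. For $x=(y,h)$ we obtain the equivalent problem

$$\mathfrak m(t;\partial_tx,x')+\mathfrak a(t;x,x')=\langle g(t),x'\rangle,\qquad x'\in\mathcal V=V\times H^{5/2}(\Gamma_0).$$

Here $\mathfrak m(t)$ is an equivalent inner product on $\mathcal H=L^2_\sigma\times H^1(\Gamma_0)$, where $L^2_\sigma$ is the $L^2$ closure of $V$. The form $\mathfrak a(t)$ is bounded on $\mathcal V$. Both forms are smooth in $t$.

The principal part of $\mathfrak a(t;x,x)$ is

$$\int2\nu^\pm|Dy|^2+\frac\sigma2\langle\Lambda\Delta_\Gamma h,\Delta_\Gamma h\rangle\ge C^{-1}\|x\|_{\mathcal V}^2-C\|h\|_{H^2}^2.$$

The other terms have the following bounds:

- $C\|h\|_{H^1}\|y\|_{H^1}$ for the traction term and the viscous term containing $\ell(h\mathbf a)$;
- $C\|x\|_{\mathcal V}\|y\|$ for the remaining momentum terms;
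- $C\|x\|_{\mathcal V}\|h\|_{H^2}$ for the remaining interface terms.

Interpolation gives $\mathfrak a(t;x,x)\ge C^{-1}\|x\|_{\mathcal V}^2-C\|x\|_{\mathcal H}^2$.

The Galerkin solutions vanish near $-\tau$. Differentiate their equations $j$ times and test with $\partial_t^jx$. By induction, $\partial_t^jx$ is bounded in $L^\infty\mathcal H\cap L^2\mathcal V$ for every $j$. Thus there is a solution $x\in C^\infty([-\tau,T];\mathcal V)$.

*Space regularity.* Suppose $w\in C_t^\infty H^j$ and $h\in C_t^\infty H^{j+3/2}$, as holds for $j=1$. Then $m\in C_t^\infty H^j$. Moving $\partial_tw$ to the right side, (E1) gives $(w,q)\in C_t^\infty(H^{j+1}\times H^j)$. The interface equation gives $\Lambda\Delta_\Gamma h\in C_t^\infty H^{j-1/2}$, so $h\in C_t^\infty H^{j+5/2}$ by (E2).

Smoothness in $t$ is preserved because the pulled-back Stokes operator, $1+\Lambda$ and $1-\Delta_\Gamma$ are smooth families of isomorphisms. Induction on $j$ finishes the proof. ∎

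## 6. Proof of Proposition 2

### 6.1. Formal series

We use series of Vishik–Lyusternik type,

$$g=\sum_k\varepsilon^k\big(\bar g_k(x,t)+\tilde g_k(s,t,z)\big),\qquad z=r/\varepsilon,$$

with finitely many negative powers. The *regular* coefficients $\bar g_k$ are smooth up to the boundary of each phase. The *layer* coefficients $\tilde g_k$ are smooth in $(s,t)$ with values in the Schwartz class of each closed half-line. There are layers on both sides of $\Gamma_t$, and at $\partial\Omega$ for $z\le0$. Write $g=O(j,l)$ if $\bar g_k=0$ for $k<j$ and $\tilde g_k=0$ for $k<l$.

Derivatives are defined by the chain rule. Products of regular and layer terms are defined by one-sided Taylor expansion in $r=\varepsilon z$. Let $c_0$ have regular part $\pm1$, layer part $\theta(z)\mp1$ at $\Gamma_t$, and no layer at $\partial\Omega$. For $c=c_0+O(1,1)$, define $f(c)$ and $\nu(c)$ by Taylor expansion about $c_0$.

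A finite sum is *realized* as the function $\sum\varepsilon^k(\bar g_k+\zeta(r)\tilde g_k(s,t,r/\varepsilon))$. By Taylor's theorem and rapid decay, realization respects these operations to all orders. In particular, a formal residual $O(M,M)$ gives an actual residual $O(\varepsilon^{M-j})$ in $C^j$ of each phase.

We displace the interface by the Hanzawa map

$$X(x,t)=x+\zeta(r)\mathsf h(s,t)n,\qquad\mathsf h=\sum_{k\ge1}\varepsilon^kh_k,$$

which is the identity near $\partial\Omega$. Residuals are computed with the pulled-back derivatives

$$\nabla^X=(\nabla X)^{-T}\nabla,\qquad\partial_t^X=\partial_t-\partial_tX\cdot\nabla^X.$$

Near $\Gamma_t$ we have $r\circ X^{-1}=r-\mathsf h\circ s$. Therefore

$$
\begin{gathered}
\Delta^X=|\nabla^Xr|^2\partial_r^2+(\Delta^Xr)\partial_r+\mathcal T,\\
|\nabla^Xr|^2=1+|\nabla(\mathsf h\circ s)|^2\circ X,\qquad\Delta^Xr=\big(\Delta r-\Delta(\mathsf h\circ s)\big)\circ X.
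\end{gathered}\tag{21}
$$

Each term of $\mathcal T$ contains at least one derivative in $s$ and at most one in $r$.

Consider finite sums with $u-u_0$, $\mu-\mu_0$, $c-c_0=O(1,1)$ and $p-p_0=O(1,0)$. We say that they have *level $k$* if the following hold:

- $R_1,R_3=O(k,k-1)$ and $R_2,R_4=O(k,k)$.
- On $\Gamma_t$, $[c]=O(\varepsilon^{k+1})$, while $[\partial_rc]$, $[\mu]$, $[\partial_r\mu]$, $[u]$ and $[S\nabla^Xr]$ are $O(\varepsilon^k)$.
- On $\partial\Omega$, $u$, $\partial_rc$ and $\partial_r\mu$ are $O(\varepsilon^k)$.

The fields $(u_0,p_0,c_0,\mu_0)$, with $\mathsf h=0$, have level zero.

### 6.2. Raising the level

Given fields of level $k$, add the increments

$$
\begin{gathered}
\delta\mathsf h=\varepsilon^kh,\qquad\delta u=\varepsilon^k\bar w+\varepsilon^{k+1}\tilde w,\qquad\delta p=\varepsilon^k(\bar q+\tilde q),\\
\delta\mu=\varepsilon^k\bar m+\varepsilon^{k+1}\tilde m,\qquad\delta c=\varepsilon^{k+1}(\bar e+\tilde e).
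\end{gathered}
$$

For $k=0$ we take $h,\bar w,\bar q,\bar m=0$. Below, $g$ denotes any smooth quantity determined by the old fields. In (a)–(c) we determine $\bar e$ and the layer increments in terms of $(h,\bar w,\bar q,\bar m)$.

**(a) The chemical potential.** The order-$k$ regular coefficient of $R_4$ vanishes if

$$f'(\pm1)\bar e=\bar m+\bar R_{4,k}.$$

By (21), the leading changes of $|\nabla^Xr|^2$ and $\Delta^Xr$ on $\Gamma_t$ are $\varepsilon^{k+1}\gamma(s,t)$, for some $\gamma$, and $-\varepsilon^k(\Delta_\Gamma h+|\nabla n|^2h)$. Since $\nabla_sc=O(1,1)$, the operator $\mathcal T$ contributes nothing at order $k$.

Put $E=\bar e^\pm+\tilde e$ for $\pm z>0$, where $\bar e^\pm$ are the traces. The order-$k$ layer coefficient vanishes if

$$E''-f'(\theta)E=-\bar m^\pm+(\Delta_\Gamma h+|\nabla n|^2h)\theta'-\gamma\theta''-\bar R_{4,k}^\pm-\tilde R_{4,k}.\tag{22}$$

Prescribe $[E]$ and $[E']$ so as to cancel the leading coefficients of $[c]$ and $[\partial_rc]$.

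Subtract a function with these jumps and with the limits $\bar e^\pm$, and apply the Fredholm alternative on $\mathbb R$. Equation (22) is solvable exactly when the integral of its right side against $\theta'$ equals $[E]\theta''(0)-[E']\theta'(0)$. Fixing the kernel component makes the solution smooth in $(s,t)$. It approaches its limits rapidly because $f'(\pm1)>0$.

Now $\int\theta'\theta''=0$, and $\theta'$ has integral one on each half-line. So the solvability condition, together with cancellation of the leading jump of $\mu$, is equivalent to

$$2\bar m^\pm=\sigma(\Delta_\Gamma h+|\nabla n|^2h)+g.\tag{23}$$

At $\partial\Omega$, solve $\tilde e''-f'(-1)\tilde e=-\tilde R_{4,k}$ for $z<0$, with $\tilde e'(0)$ chosen to cancel the leading coefficient of $\partial_rc$. This always has a unique decaying solution.

**(b) The phase equation.** On $\Gamma_t$, the leading change of $(\partial_t^X+u\cdot\nabla^X)r$ is $\varepsilon^k(\bar w^\pm\cdot n-\dot h)$. By (21), changing $\Delta^X$ changes $\Delta^X\mu$ only by $O(k,k)$. Hence the order-$(k-1)$ layer coefficient of $R_3$ vanishes if

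$$\tilde m''=\theta'(\bar w^\pm\cdot n-\dot h)+\tilde R_{3,k-1}.$$

Integrate twice from infinity on each half-line. At $\partial\Omega$ the term with $\theta'$ is absent. Since $[\tilde m']=-\int_{z\ne0}\tilde m''$, the conditions on $\partial_r\mu$ become

$$2\dot h=(\bar w^++\bar w^-)\cdot n-[\partial_r\bar m]+g\ \text{ on }\Gamma_t,\qquad\partial_r\bar m=g\ \text{ on }\partial\Omega.\tag{24}$$

**(c) The fluid equations.** The quantities $c$, $u$, $S$ and the first derivatives of $u,\mu$ are $O(0,0)$. Their increments are $O(k,k)$. So the only change in $R_1$ at layer order $k-1$ is $-\partial_z\tilde\tau$, where $\tilde\tau$ is the order-$k$ layer increment of $S\nabla^Xr$. It has the form

$$\tilde\tau=\nu(c_0)\big(\tilde w'+(\tilde w'\cdot n)n\big)-\tilde qn+(\text{layer terms determined by }\bar w,h).$$

Similarly, the order-$k$ layer increment of $R_2$ is $\tilde w'\cdot n$ plus a layer term determined by $h$.

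Choose $\tilde\tau$ as the decaying primitive of $\tilde R_{1,k-1}$ on each half-line. The equation for $R_2$ determines $\tilde w'\cdot n$. The tangential part of the formula for $\tilde\tau$ determines the rest of $\tilde w'$, and its normal part determines $\tilde q$. Integrate from infinity to obtain $\tilde w$.

The chosen $\tilde\tau$ depends only on the old fields. So the remaining conditions are

$$[\bar w]=g,\quad[\bar\tau]=g\ \text{ on }\Gamma_t,\qquad\bar w=g\ \text{ on }\partial\Omega,\tag{25}$$

where $\bar\tau$ is the order-$k$ regular increment of $S\nabla^Xr$.

**(d) The case $k=0$.** The order-zero regular parts of $R_1,R_2,R_3$ vanish by (2). Equation (22) reads

$$E''-f'(\theta)E=-\mu_0+H\theta',\qquad[E]=[E']=0.\tag{26}$$

It is solvable because $2\mu_0=\sigma H$.

Since $\tilde R_{3,-1}=\theta'(\partial_tr+u_0\cdot n)$, the interface condition in (24) is $2(\partial_tr+u_0\cdot n)=[\partial_n\mu_0]$. After (c), the order-zero layer part of $Sn$ has zero $z$-derivative, so it vanishes. The interface conditions in (25) thus reduce to $[u_0]=0$ and $[S_0]n=0$. The conditions on $\partial\Omega$ also hold by (2). We have reached level one.

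**(e) The case $k\ge1$.** Put $\xi=\zeta hn$ and introduce Alinhac's good unknowns:

$$\bar w=w+\xi\cdot\nabla u_0,\qquad\bar q=q+\xi\cdot\nabla p_0,\qquad\bar m=m+\xi\cdot\nabla\mu_0.$$

Suppose a regular series with leading term $a_0$ has leading increment $\varepsilon^k(a+\xi\cdot\nabla a_0)$. Then, for any space or time derivative $\partial$, its pulled-back derivative has leading increment $\varepsilon^k(\partial a+\xi\cdot\nabla\partial a_0)$.

Since the leading fields solve (2), the order-$k$ regular increments of $R_1,R_2,R_3$ are therefore the linearizations of the bulk equations of (2), applied to $(w,q,m)$. Requiring these increments to cancel the old residuals gives the first two lines of (19).

On $\Gamma_t$ we have

$$
\begin{gathered}
[\bar w]=[w]+h[\partial_ru_0],\qquad\bar m=m+h\,\partial_r\mu_0,\qquad\partial_r\bar m=\partial_rm+h\,\partial_r^2\mu_0,\\
\bar\tau=(2\nu^\pm Dw-qI)n+h(\partial_rS_0)n-S_0\nabla_\Gamma h.
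\end{gathered}
$$

Hence (23)–(25) become the remaining lines of (19), with $\mathbf a=-[\partial_ru_0]$. This field is tangential because $[u_0]=0$ and $\operatorname{div}u_0=0$.

It remains to check (20). The data $g_2,g_4,g_8$ are minus the order-$k$ coefficients of $\bar R_2$, $[u]$ and $u|_{\partial\Omega}$. Realize the old velocity, compose it with $X^{-1}$, and apply the divergence theorem in each displaced phase. Divide by $\varepsilon^k$ and let $\varepsilon\to0$. The layer part of $R_2$ has integral $O(\varepsilon^{k+1})$, so the limit is (20).

Lemma 7 now supplies $(w,q,m,h)$, and (a)–(c) supply the other increments. We have reached level $k+1$.

### 6.3. Realization

Realize fields of a large level $M$ and compose them with $X^{-1}$. They are smooth on each side of $\Gamma_t^\varepsilon=X(\Gamma_t,t)$, and their derivatives of order $j$ are $O(\varepsilon^{-j})$. Call a quantity *negligible* if, for each $j$, it is $O(\varepsilon^{M-C_j})$ in $C^j$, with $C_j$ independent of $M$. The residuals in each phase are negligible. So are the jumps and boundary values listed in §6.1.

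All other jumps are negligible too. To see this, use normal coordinates of $\Gamma_t^\varepsilon$. The divergence equation controls the normal part of $[\partial_nu]$. The traction condition then controls its tangential part and $[p]$. Moreover, the equations can be solved for $\partial_n^2c$, $\partial_n^2\mu$, the normal part of $\partial_nu$, the tangential part of $\partial_n^2u$, and $\partial_np$. Differentiating them controls the higher jumps inductively, with a fixed loss of powers of $\varepsilon$ at each step.

We make three corrections.

1. Remove the jumps of the normal derivatives through order five, by subtracting a cut-off Taylor polynomial on one side. The fields are now $C^5$ in space and time.
2. Near $\partial\Omega$, subtract $\zeta\,u|_{\partial\Omega}$, $\zeta r\,\partial_nc|_{\partial\Omega}$ and $\zeta r\,\partial_n\mu|_{\partial\Omega}$ from the respective fields.
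3. The divergence of the velocity now has mean zero. Subtract the stationary Stokes solution with this divergence, zero force and zero boundary values.

By $L^q$ Stokes regularity [14], the last correction, like the others, is $O(\varepsilon^{M-C})$ in $C^3$ of each phase. For large $M$, the resulting family satisfies the boundary conditions, is solenoidal, and has $\mathcal R\le C\varepsilon^N$.

It remains to check (A1)–(A3) and (4). Near the interface let $\hat r=r-\mathsf h\circ s$. Both $\hat r$ and $r_\varepsilon$ are smooth in $\varepsilon$, vanish on $\Gamma_t^\varepsilon$, and equal $r$ at $\varepsilon=0$. Hence $\nabla\hat r-\nabla r_\varepsilon=O(\varepsilon)$. Together with $|\nabla\hat r|^2=1+O(\varepsilon^2)$, this gives $\nabla\hat r\cdot\nabla r_\varepsilon=1+O(\varepsilon^2)$. Integrating along normals,

$$\hat r=r_\varepsilon(1+O(\varepsilon^2)).$$

After decreasing $\delta$, we obtain the expansion in (A1), with $c_1$ the solution $E$ of (26) transported to $\Gamma_t^\varepsilon$. Differentiating (26) and integrating against $\theta'$ gives $\int f''(\theta)\theta'^2E\,dz=0$. This proves (A1).

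The layer parts of $c-c_0$, $u$ and $\mu$ all carry a factor $\varepsilon$. Also, $Z\hat r=O(\varepsilon)$, and the layer at $\partial\Omega$ does not move. Differentiating the realized sums therefore gives (A2) and (A3).

Finally, $u_0$ and $\mu_0$ are Lipschitz, and $X-\mathrm{id}=O(\varepsilon)$. Hence

$$|u_A-u_0|+|\mu_A-\mu_0|+|c_A-\theta(r_\varepsilon/\varepsilon)|\le C\varepsilon.$$

The layers decay rapidly and the leading fields are piecewise smooth, so

$$|\nabla(u_A-u_0)|+|\nabla(\mu_A-\mu_0)|\le C\varepsilon+C\big(1+\varepsilon^{-1}\operatorname{dist}(x,\Gamma_t\cup\partial\Omega)\big)^{-1}.$$

The right side has $L^2$ norm $O(\varepsilon^{1/2})$. This proves (4) for the approximation, and completes the proofs of Proposition 2 and Theorem 1. ∎
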